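\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\V{\mathbb V}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\ev{\operatorname{ev}}
\def\id{\operatorname{id}}
\def\res{\mathrm{res}}
\def\eps{\varepsilon}
\def\ot{\otimes}
\def\ogr{\otimes^{\mathrm{gr}}}
\def\hot{\mathbin{\widehat\otimes}}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\hg{\hat{\mathfrak g}}
\def\hh{\hat{\mathfrak h}}
\def\hn{\hat{\mathfrak n}}
\def\U{\mathcal U}
\def\cO{\mathcal O}
\def\bO{\bar{\mathcal O}}
\def\cP{\mathcal P}
\def\cK{\mathcal K}
\def\fR{\mathfrak R}
\def\fZ{\mathfrak Z}
\def\<{\langle}
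\def\>{\rangle}

\begin{document}

\title[Peter-Weyl theorem for the affine big cell]
{A Peter-Weyl theorem for the affine big cell and\\ big projective modules at the critical level.}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Styrkas proved that each block of the algebra of regular functions on the big cell of a simple group
is the tensor product of a big projective module and its dual over the center of the enveloping algebra.
We extend this theorem to untwisted affine Kac-Moody algebras, with no integrality or regularity assumption on the weights.

At the critical level every block of the regular representation is isomorphic to $P_\lambda^* \hot_Z P_\lambda$,
where $P_\lambda$ is the pro-projective cover of one simple module and $Z$ is the degree zero part of the Feigin-Frenkel center.
We also prove Soergel's structure and endomorphism theorems for unrestricted critical blocks, and compute their graded centers.
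These are quotients of the degreewise completed Feigin-Frenkel center, which confirms a conjecture of Arakawa and Fiebig.

At an arbitrary level we obtain a Peter-Weyl theorem in which the principal $\mathcal W$-algebra replaces the center.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction.}

Let $G$ be a simply connected simple complex Lie group with Lie algebra $\g$. The Peter-Weyl theorem recovers the regular
functions on $G$ from the simple finite-dimensional modules: $\fR(G)$ is the direct sum of the spaces $L^*\ot L$ of their matrix elements.
If the functions are allowed to have poles outside the big cell $G_0=N_-TN_+$, one obtains the matrix elements of all modules
with integral weights in the category $\cO$. This category is not semisimple, but Styrkas \cite[Theorem 5.4]{St} found that one module per block is still enough:
\begin{equation}\label{eq:Styrkas}
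\fR(G_0)\cong\bigoplus_{\lambda\in-\mathbf P^{++}}\bar P_\lambda^*\ot_{Z(\g)}\bar P_\lambda .
\end{equation}
Here $-\mathbf P^{++}$ is the set of strictly antidominant integral weights, $\bar P_\lambda$ is the big projective $\g$-module,
and $Z(\g)$ is the center of $\U(\g)$. He also realized $\bar P_\lambda$ in the Whittaker vectors of $\fR(G_0)$, in the manner of the Borel-Weil theorem.

Formula \eqref{eq:Styrkas} is a dual form of Soergel's structure and endomorphism theorems \cite{So}; the underlying statements about
finite-dimensional algebras are discussed in \cite{KSX,FK}. Fiebig \cite{Fi1,Fi2} extended Soergel's theory to noncritical blocks of symmetrizable Kac-Moody algebras.
At the critical level, the results of this kind known to us concern the deformed \emph{restricted} category, on which all central elements of nonzero degree vanish:
K\"ubel \cite{Ku} computed centers of its blocks, and Fiebig \cite{Fi3} proved both theorems for subquotients attached to certain multiplicity free projectives.
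Frenkel and Gaitsgory \cite{FG} used a module induced from the big projective $\g$-module to study critical representations supported on regular opers.
Peter-Weyl theorems for infinite-dimensional groups were obtained in \cite{KP} for integrable modules, and in \cite{FKM,FKMO} for current groups and Iwahori groups.

In this paper we treat the big cell $\hat G_0$ of the untwisted affine Kac-Moody group with Lie algebra $\hg$. Its regular representation,
enlarged to allow arbitrary complex weights, is a direct sum of $\hg\oplus\hg$-modules $\fR_\Lambda$ indexed by the blocks $\Lambda$ of the affine category $\cO$.
Suppose that $\Lambda$ has the critical level. Choose $\lambda\in\Lambda$ whose restriction $\bar\lambda$ to the Cartan subalgebra of $\g$ is antidominant,
and let $P_\lambda$ be the inverse limit of the projective covers of the simple module $L_\lambda$ in the truncations of the block.
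Let $\fZ=\C[S_{i,n}]$ be the algebra of Segal-Sugawara operators, and $Z$ its degree zero part, which commutes with all of $\hg$.
Our main result, Theorem \ref{thm:main}, is that matrix elements give an isomorphism
\begin{equation}\label{eq:main}
\fR_\Lambda\cong P_\lambda^*\hot_Z P_\lambda .
\end{equation}
The hat means that we divide by the closure of the usual relations. In particular, the critical level part of the regular representation is
\begin{equation}
\fR(\hat G_0)_{\mathrm{crit}}\cong\bigoplus_{\bar\lambda\in-\mathbf P^{++}}P_\lambda^*\hot_Z P_\lambda ,
\end{equation}
with the same index set as in \eqref{eq:Styrkas}.

The proof of \eqref{eq:Styrkas} in \cite{St} deforms a block until its Verma modules are simple and have distinct central characters.
No such deformation exists inside the critical hyperplane, where the weights $\lambda+n\delta$ are linked for all $n\in\Z$.
We work instead with the grading of $\hg$ by the loop rotation. We first prove a Peter-Weyl theorem for each truncation of the block,
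using all the shifts $P_{\lambda+n\delta}$ and the whole algebra $\fZ$ (Theorem \ref{thm:truncated}). It needs no completion,
and its top degree component is \eqref{eq:Styrkas}. We then remove the shifts by means of a divisibility property of the Segal-Sugawara operators.

The same arguments determine the graded center $\mathcal A=\bigoplus_n\mathcal A_n$ of a critical block.
Arakawa and Fiebig \cite[\S1.3]{AF} conjectured that it is a quotient of the center of the completed enveloping algebra.
We prove this for the degreewise completion, and obtain in Theorem \ref{thm:center} an isomorphism of vector spaces
\begin{equation}
\mathcal A_n\cong\prod_{l\ge0}\fZ^-_{n-l}\ot\End_\g(\bar P_{\bar\lambda})\ot\fZ^+_l ,
\end{equation}
where $\fZ^\pm$ is generated by the $S_{i,j}$ with $\pm j>0$. The algebra $\mathcal A$ is also the graded endomorphism algebra of $P_\lambda$.

Away from the critical level one projective module is in general not enough. The truncated theorem, however, holds for every block at every level
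if $\fZ$ is replaced by the principal $\mathcal W$-algebra (Theorem \ref{thm:W}). The Borel-Weil realization is then given by the Drinfeld-Sokolov reduction.

We use three results without proof: Soergel's theorems for $\g$, the description of the center and of Verma modules at the critical level
\cite{FF,Fr,AF}, and, in the last section only, Arakawa's theorem on the reduction functor \cite{A1}.
They are stated as Theorems \ref{thm:Soergel}, \ref{thm:FF} and \ref{thm:Arakawa}.

\section{Notation and preliminaries.}

\subsection{Big projective modules for $\g$}

Let $\g=\n_-\oplus\h\oplus\n_+$ be a simple complex Lie algebra of rank $r$. We write $\bO$ for its BGG category,
and $\bar M_\mu,\bar L_\mu,\bar P_\mu$ for the Verma, simple and indecomposable projective modules. Our reference for standard facts is \cite{H}.
For both $\g$ and $\hg$, we denote by $V[\nu]$ a weight subspace of $V$, by $V^*$ the restricted dual, and by $V^c$ the contragredient module.

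We always work with weights in one coset of the root lattice. Two such weights have the same central character exactly when
they lie in the same orbit of the dot action of the integral Weyl group $W_{\mathrm{int}}$. Every orbit contains a weight whose Verma module is projective.
It also contains a unique \emph{antidominant} weight $\mu$, for which $\<\mu+\rho,\beta^\vee\>\notin\Z_{>0}$ for all positive roots $\beta$.
For antidominant $\mu$ the module $\bar P_\mu$ is called \emph{big}, and the dimension of $\mathcal C_\mu=\End_\g(\bar P_\mu)$ is the size of the orbit.
Finite direct sums of big projectives are precisely the modules which are both projective and injective.
Hence this class is stable under tensoring with finite-dimensional modules.

Soergel's functor
\begin{equation}
\V(E)=\bigoplus_{\mu\text{ antidominant}}\Hom_\g(\bar P_\mu,E)
\end{equation}
is exact, takes values in $Z(\g)$-modules, and is one-dimensional on Verma modules.

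\begin{thm}[\cite{So}]\label{thm:Soergel}
For antidominant $\mu$ the map $Z(\g)\to\mathcal C_\mu$ is surjective. For $E,Q\in\bO$ with $Q$ projective, the map
$\Hom_\g(E,Q)\to\Hom_{Z(\g)}(\V E,\V Q)$ is bijective.
\end{thm}

\begin{lem}\label{lem:finite}
Let $Q\in\bO$ be projective and $I=Q^c$. Let $N$ be a union of modules from $\bO$ with $\V N=0$. Then $\Hom_\g(N,Q)=\Hom_\g(I,N)=0$.
Every exact sequence $0\to N\to E\to I\to0$, in which $E$ is a union of modules from $\bO$, splits.
\end{lem}

\begin{proof}
Passing to finitely generated submodules, we may assume that $N,E\in\bO$. Then $\V N^c=0$ as well, and both vanishing statements follow from Theorem \ref{thm:Soergel}.
The inclusion $Q\to E^c$ induces an isomorphism $\V Q\to\V E^c$. By the same theorem its inverse comes from a retraction $E^c\to Q$.
\end{proof}

\subsection{The affine category $\cO$ and its truncations}

Let $\hg=\hg'\oplus\C\mathbf d$, where $\hg'=\g[t,t^{-1}]\oplus\C\mathbf c$ and $\mathbf d=t\partial_t$.
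Let $\hg=\hn_-\oplus\hh\oplus\hn_+$ be the triangular decomposition, and $\delta$ the smallest positive imaginary root.
The word \emph{degree} refers to the eigenvalue of $\mathbf d$, and $\hg_n$, $V_n$ denote components of degree $n$.
For $\mu\in\hh^*$ we put $\deg\mu=\<\mu,\mathbf d\>$ and $\bar\mu=\mu|_\h$, and we call $\mu$ antidominant if $\bar\mu$ is.

The category $\cO$ consists of the $\hh$-diagonalizable, locally $\hn_+$-finite $\hg$-modules. We do not require finite generation.
Its Verma and simple modules are denoted $M_\mu$ and $L_\mu$. If $V\in\cO$ is finitely generated, then each $V_n$ belongs to $\bO$.
The module $L_{n\delta}$ is one-dimensional, and we put $V\<n\>=V\ot L_{n\delta}$.

The category $\cO$ is the product of blocks $\cO_\Lambda$, where $\Lambda\subset\hh^*$ runs over the classes of the equivalence relation generated by
$[M_\mu:L_\nu]\ne0$, see \cite{DGK,RW1}. We fix $\Lambda$ and denote its level by $k$. After a twist by a one-dimensional module we may assume that
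all $\mu\in\Lambda$ have integer degree. By \cite{KK}, the set $\Lambda_n=\{\mu\in\Lambda\mid\deg\mu=n\}$ is a union of $W_{\mathrm{int}}$-orbits.
It is finite, since the Casimir eigenvalue $(\bar\mu+\rho,\bar\mu+\rho)+2(k+h^\vee)\deg\mu$ is constant on $\Lambda$. We set
\begin{equation}
\cO^m=\{V\in\cO_\Lambda\mid V_n=0\text{ for all }n>m\}.
\end{equation}

For $\mu\in\Lambda$ with $\deg\mu\le m$, the module $L_\mu$ has a projective cover $P^m_\mu$ in $\cO^m$. It is generated by a vector of weight $\mu$,
has a finite Verma flag, and satisfies the BGG reciprocity $(P^m_\mu:M_\nu)=[M_\nu:L_\mu]$ for $\deg\nu\le m$, see \cite{RW1,Fi1}.
We put $P^m_\mu=0$ for $m<\deg\mu$. In all cases $P^m_\mu$ is the largest quotient of $P^{m+1}_\mu$ which lies in $\cO^m$.

For $E\in\bO$ let $\Ind_mE=\U(\hg)\ot_{\U(\hg_{\ge0})}E$, where $\hg_{>0}$, $\mathbf c$, $\mathbf d$ act on $E$ by $0$, $k$, $m$.
This functor is exact, and for $\mu\in\Lambda_m$ it takes $\bar M_{\bar\mu}$ to $M_\mu$ and $\bar P_{\bar\mu}$ to $P^m_\mu$.

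\begin{lem}\label{lem:components}
The graded components of $P^m_\mu$ are projective in $\bO$. If $\mu$ is antidominant, they are direct sums of big projectives.
\end{lem}

\begin{proof}
Let $\mathbf c,\mathbf d$ act on $\bar P_{\bar\mu}$ by $k,\deg\mu$, and let $E$ be the quotient of $\U(\hg_{\ge0})\ot_{\U(\hg_0)}\bar P_{\bar\mu}$
by its components of degree $>m$. For $V\in\cO^m$ we have
$$\Hom_{\hg}\bigl(\U(\hg)\ot_{\U(\hg_{\ge0})}E,\,V\bigr)=\Hom_\g(\bar P_{\bar\mu},V_{\deg\mu}).$$
This functor is exact and does not vanish on $L_\mu$, so $P^m_\mu$ is a direct summand of the induced module.
By the PBW theorem, each graded component of the latter is the tensor product of $\bar P_{\bar\mu}$ with a finite-dimensional $\g$-module.
\end{proof}

\begin{lem}\label{lem:representable}
Let $\Gamma$ be an exact linear functor from $\cO^m$ to vector spaces. Assume that it commutes with direct sums, vanishes on $\cO^{n-1}$ for some $n$,
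and is finite-dimensional on simple modules. Then $\Gamma$ is represented by the finitely generated projective module
$Q=\bigoplus_\mu (P^m_\mu)^{\oplus\dim\Gamma(L_\mu)}$.
\end{lem}

\begin{proof}
The sum is finite, because only weights with $n\le\deg\mu\le m$ contribute. Lifting bases of $\Gamma(L_\mu)$ to $\Gamma(P^m_\mu)$, we obtain a natural map
$\Hom(Q,V)\to\Gamma(V)$. It is bijective when $V$ is simple or belongs to $\cO^{n-1}$. A finitely generated $V$ has a finite filtration with subquotients of these two kinds,
since $V_n\oplus\dots\oplus V_m$ has finite length over $\g$. Finally, both functors commute with directed unions.
\end{proof}

\subsection{The critical level}\label{sec:critical}

Suppose that $k=-h^\vee$. Then $\Lambda=W_{\mathrm{int}}\cdot\lambda+\Z\delta$ by \cite{KK}, where $\lambda$ is the unique antidominant weight in $\Lambda_0$.
We keep this meaning of $\lambda$ whenever the level is critical.

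\begin{thm}\label{thm:FF}
\ 
\begin{enumerate}
\item[(a)] The center of the completed enveloping algebra of $\hg'$ at the critical level contains a dense polynomial subalgebra
$\fZ=\C[S_{i,n}\mid 1\le i\le r,\ n\in\Z]$. Each $S_{i,n}$ is a sum of normally ordered monomials of degree $n$ and of bounded length.
On vectors annihilated by $\hg_{>0}$, the operators $S_{1,0},\dots,S_{r,0}$ act as a fixed system of generators of $Z(\g)$.
\item[(b)] Let $\fZ^\pm=\C[S_{i,n}\mid\pm n>0]$. For $\mu\in\Lambda$ the module $M_\mu$ is free over $\fZ^-$, and $\End_{\hg'}(M_\mu)=\fZ^-$.
\item[(c)] Let $M^{\res}_\mu=M_\mu/\sum_{i,\,n<0}S_{i,n}M_\mu$. The multiplicity $[M^{\res}_\mu:L_{\lambda+j\delta}]$ equals $1$ for $j=\deg\mu$, and $0$ otherwise.
\end{enumerate}
\end{thm}

Part (a) is the Feigin-Frenkel theorem \cite{FF,Fr}; for its last sentence see \cite[Theorem 3]{A3}. For (b) see \cite[\S9.5]{Fr} and \cite[\S5]{AF}.
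Part (c) is \cite[Theorem 1.2(1)]{AF}. We denote by $\fZ_n$ and $\fZ^\pm_n$ the components of degree $n$. We also need the contragredient form of (b).

\begin{lem}\label{lem:dualVerma}
As a $\fZ^+$-module, $M^c_\mu$ is the restricted dual of a free module. The common kernel of the $S_{i,n}$, $n>0$, on $M^c_\mu$ is $(M^{\res}_\mu)^c$.
\end{lem}

\begin{proof}
Taking adjoints of operators on $M^c_\mu$ gives a degree reversing homomorphism $\tau:\fZ\to\End_{\hg'}(M_\mu)=\fZ^-$.
It sends $S_{i,n}$ to zero for $n<0$ and to a scalar for $n=0$. Both claims follow once we know that $\tau:\fZ^+\to\fZ^-$ is bijective.

Let $n>0$. The Chevalley anti-involution takes a sum of normally ordered monomials of bounded length to a sum of the same kind.
Hence it takes $S_{i,-n}$ to a central element of degree $n$, which is a limit of elements of $\fZ_n$. On $M^c_\mu$ the space $\fZ_n$ has the same image as the
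finite-dimensional space $\fZ^+_n$, so this limit acts as an element of $\fZ^+_n$. Thus $S_{i,-n}\in\tau(\fZ^+)$, and $\tau(\fZ^+)=\fZ^-$.
Injectivity follows from $\dim\fZ^+_n=\dim\fZ^-_{-n}$.
\end{proof}

\section{The regular representation on the affine big cell.}

\subsection{Matrix elements}

In this section the level is arbitrary. We use the Lie algebraic model of the regular representation, as in \cite[\S4.1]{St}. The two regular actions on $\U(\hg)^*$ are
\begin{equation}
(\varrho_1(a)\varphi)(x)=-\varphi(ax),\qquad(\varrho_2(a)\varphi)(x)=\varphi(xa),\qquad a\in\hg,\ x\in\U(\hg).
\end{equation}
Using the PBW decomposition and the restricted duals of $\U(\hn_\pm)$, we define
\begin{equation}
\fR=\U(\hn_-)^*\ot\C[\hh^*]\ot\U(\hn_+)^*\subset\U(\hg)^*,
\end{equation}
where $\C[\hh^*]$ is the span of the characters $e^\mu$ of $\U(\hh)$. The subspace involving only the characters of the maximal torus $\hat T$
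is the algebra $\fR(\hat G_0)$ of regular functions on $\hat G_0=\hat N_-\hat T\hat N_+$.

For a finitely generated $V\in\cO$, the matrix elements define a $\hg\oplus\hg$-homomorphism
\begin{equation}
\Phi:V^*\ot V\to\U(\hg)^*,\qquad\Phi(\xi\ot v)(x)=\<\xi,xv\>.
\end{equation}
We write $\ev(\varphi)=\varphi(1)$.

\begin{prop}
The space $\fR$ is spanned by the matrix elements of finitely generated modules in $\cO$.
\end{prop}

\begin{proof}
The argument of \cite[Proposition 4.1]{St} applies. If $\xi$ and $v$ are weight vectors, only finitely many weight components of $\U(\hn_-)$ and $\U(\hn_+)$
act nontrivially on $\xi$ and on $v$ respectively. Hence $\Phi(\xi\ot v)\in\fR$. Conversely, let $\varphi=\varphi_-\ot e^\mu\ot\varphi_+$ with homogeneous $\varphi_\pm$.
It is a weight vector for both actions and is $\varrho_2(\hn_+)$-finite. Under $\varrho_2$ it therefore generates a module $V\in\cO$, and $\ev$ vanishes on all weight subspaces of $V$ but one.
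Thus $\ev\in V^*$ and $\varphi=\Phi(\ev\ot\varphi)$.
\end{proof}

Let $\fR_\Lambda$ and $\fR^m_\Lambda$ be the spans of the matrix elements of finitely generated modules in $\cO_\Lambda$ and in $\cO^m$. Then
\begin{equation}
\fR=\bigoplus_\Lambda\fR_\Lambda,\qquad\fR_\Lambda=\bigcup_m\fR^m_\Lambda .
\end{equation}
We regard $\fR_\Lambda$ and $\fR^m_\Lambda$ as objects of $\cO_\Lambda$ and $\cO^m$ by means of $\varrho_2$.

\subsection{Frobenius reciprocity}

Let $I^m_\nu$ be the space of $\varphi\in\fR^m_\Lambda$ such that $\varphi(hx)=\<\nu,h\>\varphi(x)$ for all $h\in\hh$. Then $\fR^m_\Lambda=\bigoplus_\nu I^m_\nu$ in $\cO^m$.

\begin{prop}\label{prop:Frobenius}
For a finitely generated $V\in\cO^m$, the map $f\mapsto\ev\circ f$ gives isomorphisms
\begin{equation}\label{eq:Frobenius}
\Hom(V,\fR^m_\Lambda)=\Hom(V,\fR_\Lambda)\cong V^*,\qquad\Hom(V,I^m_\nu)\cong V[\nu]^*.
\end{equation}
Each $I^m_\nu$ is contragredient to a finitely generated projective object of $\cO^m$.
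\end{prop}

\begin{proof}
The image of $f:V\to\fR_\Lambda$ lies in a finite sum of weight subspaces for $\varrho_1$, so $\xi=\ev\circ f$ belongs to $V^*$. We have $f(v)(x)=\<\xi,xv\>$.
Hence the inverse map is $\xi\mapsto\Phi(\xi\ot\cdot)$, which proves \eqref{eq:Frobenius}.

By Lemma \ref{lem:representable}, the functor $V\mapsto V[\nu]$ on $\cO^m$ is represented by a finitely generated projective $Q$.
For finitely generated $V$ we get $\Hom(V,Q^c)=\Hom(Q,V^c)=V[\nu]^*$. Every module is the union of its finitely generated submodules,
so $Q^c$ and $I^m_\nu$ represent the same functor on $\cO^m$.
\end{proof}

\section{Whittaker functors and their symmetries.}

\subsection{Whittaker functors}

The following definition allows us to treat the Feigin-Frenkel center and the $\mathcal W$-algebra together.
Let $B=\bigoplus_{j\in\Z}B_j$ be a graded associative algebra with unit. A \emph{Whittaker functor over $B$} is an exact linear functor $F=\bigoplus_nF_n$
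from $\cO_\Lambda$ to graded $B$-modules, which commutes with direct sums and has three further properties.
\begin{enumerate}
\item[(W1)] Each $F_n$ is finite-dimensional on simple modules.
\item[(W2)] For $V\in\cO^n$ there is a natural isomorphism $F_n(V)\cong\V(V_n)$, under which every element of $Z(\g)$ acts as some element of $B_0$.
\item[(W3)] For $\mu\in\Lambda_n$ we have $F(M_\mu)=B\,F_n(M_\mu)$, and $B_{n-j}\,x\ne0$ for every nonzero $x\in F_j(M^c_\mu)$.
\end{enumerate}
Condition (W3) is modelled on Arakawa's proof that the Drinfeld-Sokolov reduction preserves irreducibility \cite{A1}.

By (W2), the functor $F_n$ vanishes on $\cO^{n-1}$. Lemma \ref{lem:representable} therefore gives finitely generated projectives $\cP^m_n\in\cO^m$ such that
\begin{equation}
F_n(V)=\Hom(\cP^m_n,V),\qquad V\in\cO^m .
\end{equation}
Let $u_n\in F_n(\cP^m_n)$ correspond to the identity map. By the Yoneda lemma, $b\in B_j$ defines a morphism $\cP^m_{n+j}\to\cP^m_n$, written $v\mapsto vb$,
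such that $(bx)(v)=x(vb)$ for all $x\in F_n(V)$. This makes $\cP^m=\bigoplus_n\cP^m_n$ a right $B$-module.

\subsection{The Whittaker functor at the critical level}\label{sec:criticalfunctor}

Let $k=-h^\vee$. We abbreviate $P^m=P^m_\lambda$, fix the surjections $P^{m+1}\to P^m$, and put
\begin{equation}\label{eq:criticalfunctor}
F_n(V)=\varinjlim_m\Hom_{\hg}(P^m\<n\>,V),\qquad V\in\cO_\Lambda .
\end{equation}
An element of $F_n(V)$ is a $\hg'$-homomorphism $f:P^m\to V$ raising the degree by $n$. We let $s\in\fZ$ act by $sf=s\circ f=f\circ s$.
On $\cO^m$ the functor $F_n$ is represented by $\cP^m_n=P^{m-n}\<n\>=P^m_{\lambda+n\delta}$.

\begin{prop}\label{prop:criticalfunctor}
The functor \eqref{eq:criticalfunctor} is a Whittaker functor over $\fZ$.
\end{prop}

\begin{proof}
The modules $P^m$ are finitely generated, so $F$ commutes with direct sums and directed unions. It is exact on every $\cO^m$, hence on $\cO_\Lambda$.
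For $V\in\cO^m$ with finite-dimensional weight subspaces we have $\dim F_n(V)=[V:L_{\lambda+n\delta}]$, which gives (W1).
Property (W2) follows from $\cP^n_n=\Ind_n\bar P_{\bar\lambda}$ and Theorem \ref{thm:FF}(a).

Let $\mu\in\Lambda_n$. By Theorem \ref{thm:FF}(c), both $F(M^{\res}_\mu)$ and $F((M^{\res}_\mu)^c)$ are concentrated in degree $n$.
The first of them is $F(M_\mu)/\sum_{i,\,l<0}S_{i,l}F(M_\mu)$. Descending induction on the degree now gives $F(M_\mu)=\fZ^-F_n(M_\mu)$.
Given $0\ne x\in F_j(M^c_\mu)$, choose a nonzero $x'\in\fZ^+x$ of the largest possible degree. It is killed by all $S_{i,l}$ with $l>0$.
By Lemma \ref{lem:dualVerma} it belongs to $F((M^{\res}_\mu)^c)$, so its degree is $n$.
\end{proof}

\subsection{Natural transformations}

We return to an arbitrary level and an arbitrary Whittaker functor $F$ over $B$. The next statement lifts the surjectivity of $Z(\g)\to\mathcal C_\mu$ to $\hg$, one degree at a time.

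\begin{prop}\label{prop:density}
Every natural transformation $\theta:F_i\to F_j$ of functors on $\cO^m$ is given by an element of $B_{j-i}$. Equivalently,
\begin{equation}\label{eq:density}
\Hom(\cP^m_j,\cP^m_i)=F_j(\cP^m_i)=B_{j-i}\,u_i .
\end{equation}
If $\theta$ vanishes on $\cO^{m-1}$, then the element can be chosen in $B_{j-m}B_{m-i}$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:top}
F_m(\cP^m_i)=B_{m-i}\,u_i .
\end{equation}
The top component $Q=(\cP^m_i)_m$ is projective in $\bO$ by Lemma \ref{lem:components}, and its composition factors are of the form $\bar L_{\bar\nu}$ with $\nu\in\Lambda_m$.
By (W2), the left side of \eqref{eq:top} is the finite-dimensional $Z(\g)$-module $\V Q$, and the right side is a submodule.
Suppose that this submodule is proper. Then it is killed by a nonzero homomorphism $f$ from $\V Q$ to a one-dimensional $Z(\g)$-module.
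We can write that module as $\V\bar M_{\bar\mu}$, where $\mu\in\Lambda_m$ and $\bar M_{\bar\mu}$ is projective.
By Theorem \ref{thm:Soergel}, we have $f=\V(\phi)$ for some $\phi:Q\to\bar M_{\bar\mu}$.

Consider the coinduced module $Y=(\Ind_m\bar M^c_{\bar\mu})^c$. Its top component is $\bar M_{\bar\mu}$, and by adjunction $\phi$ extends to a $\hg$-homomorphism $\hat\phi:\cP^m_i\to Y$.
We view $\hat\phi$ as a nonzero element of $F_i(Y)$. For $b\in B_{m-i}$ we have
$$b\,\hat\phi=F(\hat\phi)(b\,u_i)=f(b\,u_i)=0 .$$
On the other hand, $Y$ has a finite filtration with subquotients $(\Ind_m\bar L_{\bar\nu})^c\subset M^c_\nu$, where $\nu\in\Lambda_m$.
By (W3) and exactness, no nonzero element of $F_i(Y)$ is killed by $B_{m-i}$. This contradiction proves \eqref{eq:top}.

Now let $\theta$ vanish on $\cO^{m-1}$, and let $T\subset\cP^m_i$ be the submodule generated by $Q$. Since $\cP^m_i/T\in\cO^{m-1}$, naturality gives $\theta(u_i)\in F_j(T)$.
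The module $T$ is a quotient of $\Ind_mQ$, so it has a finite filtration by quotients of modules $M_\nu$ with $\nu\in\Lambda_m$. By (W3), exactness and \eqref{eq:top},
$$F_j(T)=B_{j-m}F_m(T)\subset B_{j-m}B_{m-i}\,u_i .$$
This proves the last assertion, because $\theta$ is determined by $\theta(u_i)$. The first assertion follows by induction on $m$, starting from $m=i-1$, where $F_i$ vanishes.
\end{proof}

\section{Matrix elements in the truncated categories.}

Throughout this section $F$ is a Whittaker functor over $B$.

\subsection{Modules annihilated by $F$}

For $V\in\cO^m$, let $V^\circ$ be the sum of the images of all $\g$-homomorphisms from big projective $\g$-modules to the components $V_n$.
Thus $V^\circ=0$ means that $\V(V_n)=0$ for all $n$.

\begin{lem}\label{lem:trace}
The subspace $V^\circ$ is a $\hg$-submodule of $V$. Moreover:
\begin{enumerate}
\item[(a)] If $F_j(V)=0$ for all $j>n$, then $V^\circ\in\cO^n$. If $F(V)=0$, then $V^\circ=0$.
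\item[(b)] Let $I$ be contragredient to a finitely generated projective object of $\cO^m$, and let $N\in\cO^m$ satisfy $N^\circ=0$. Then
$$\Hom(I,N)=\Ext^1_{\cO^m}(I,N)=0.$$
\end{enumerate}
\end{lem}

\begin{proof}
The action map $\hg_j\ot V^\circ_n\to V_{n+j}$ is a $\g$-homomorphism. Its source is a quotient of a sum of big projectives, because $\hg_j$ is finite-dimensional. Hence $V^\circ$ is a submodule.

If $V^\circ\ne0$ has top degree $j$, then $F_j(V)\supset F_j(V^\circ)=\V(V^\circ_j)\ne0$. This gives (a).

By Lemma \ref{lem:components}, Lemma \ref{lem:finite} applies to each component $I_n$. It gives $\Hom(I,N)=0$, and taking $N=I/I^\circ$ we get $I^\circ=I$.
It also shows that an extension $0\to N\to V\to I\to0$ splits over $\g$ in every degree, say $V=N\oplus I'$.
Then $I'=V^\circ$, and therefore $I'$ is a $\hg$-submodule.
\end{proof}

\subsection{The truncated Peter-Weyl theorem}

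Let $X$ be a graded left $B$-module, and let $Y=\bigoplus_nY_n$ be a right $B$-module with $Y_{n+j}B_j\subset Y_n$. We define
\begin{equation}
X\ogr_BY=\Bigl(\bigoplus_nX_n\ot Y_n\Bigr)\Big/\bigl\<\,bx\ot y-x\ot yb\,\bigr\>,
\end{equation}
where $x\in X_n$, $b\in B_j$ and $y\in Y_{n+j}$. For $V\in\cO^m$ there is an evaluation morphism
\begin{equation}
\eps_V:F(V)\ogr_B\cP^m\to V,\qquad x\ot v\mapsto x(v).
\end{equation}
We study it by the argument which, for finite-dimensional algebras, derives a double centralizer property from dominant dimension two, cf. \cite{KSX}.

\begin{prop}\label{prop:evaluation}
For every $V\in\cO^m$, the kernel and the cokernel of $\eps_V$ are annihilated by $F$.
If $V$ is contragredient to a finitely generated projective object of $\cO^m$, then $\eps_V$ is an isomorphism.
\end{prop}

\begin{proof}
Denote the source of $\eps_V$ by $\tilde V$. Since $F_j$ is exact and commutes with direct sums, $F_j(\tilde V)=F(V)\ogr_BF_j(\cP^m)$.
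By \eqref{eq:density}, this space is spanned by the elements $x\ot bu_i=bx\ot u_j$ with $x\in F_i(V)$ and $b\in B_{j-i}$.
So each of its elements has the form $y\ot u_j$ with $y\in F_j(V)$. The map $F_j(\eps_V)$ sends $y\ot u_j$ to $y$, and is therefore bijective.

Now let $V$ be as in the second assertion. By Lemma \ref{lem:trace}, the cokernel of $\eps_V$ is zero, and its kernel $N$ is a direct summand of $\tilde V$.
Then $N$ is a quotient of a direct sum of modules $\cP^m_n$. But $\Hom(\cP^m_n,N)=F_n(N)=0$ for all $n$, so $N=0$.
\end{proof}

We put $(\cP^m)^*=\bigoplus_n(\cP^m_n)^*$. It is a graded left $B$-module.

\begin{thm}\label{thm:truncated}
For every $m$ we have $F(\fR^m_\Lambda)\cong(\cP^m)^*$, compatibly with the actions of $B$ and of $\varrho_1(\hg)$.
The matrix elements map induces an isomorphism of $\hg\oplus\hg$-modules
\begin{equation}
(\cP^m)^*\ogr_B\cP^m\cong\fR^m_\Lambda .
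\end{equation}
\end{thm}

\begin{proof}
The first assertion is \eqref{eq:Frobenius} for $V=\cP^m_n$. It identifies $\Phi$ with the evaluation morphism of $\fR^m_\Lambda=\bigoplus_\nu I^m_\nu$.
This morphism is bijective by Propositions \ref{prop:Frobenius} and \ref{prop:evaluation}.
\end{proof}

The dual statement is the affine version of Soergel's structure theorem. By Proposition \ref{prop:criticalfunctor}, it applies to every critical block with $B=\fZ$.

\begin{cor}\label{cor:structure}
Let $V,Q\in\cO^m$ be finitely generated, with $Q$ projective. Then $F$ identifies $\Hom_{\hg}(V,Q)$ with the space of degree preserving $B$-homomorphisms $F(V)\to F(Q)$.
\end{cor}

\begin{proof}
The latter space is $\Hom_{\hg}(F(V)\ogr_B\cP^m,Q)$, and the map in question is composition with $\eps_V$.
By Proposition \ref{prop:evaluation} and Lemma \ref{lem:trace}(a), the graded components of the kernel $N$ and of the cokernel $N'$ of $\eps_V$ are killed by $\V$.
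Hence $\Hom(N,Q)=\Hom(N',Q)=0$ by Lemmas \ref{lem:finite} and \ref{lem:components}. Also $\Ext^1(N',Q)=\Ext^1(Q^c,(N')^c)=0$ by Lemma \ref{lem:trace}(b).
\end{proof}

\section{Big projective modules and the structure of critical blocks.}

In this section $k=-h^\vee$, the functor $F$ is given by \eqref{eq:criticalfunctor}, and $Z=\fZ_0$.
We define the \emph{big projective module} of the block and its continuous dual by
\begin{equation}
P_\lambda=\bigoplus_\nu\varprojlim_mP^m[\nu],\qquad P_\lambda^*=\bigcup_m(P^m)^* .
\end{equation}
Both $\hg$ and $\fZ$ act on $P_\lambda$ and preserve the kernels $K^m$ of the surjections $P_\lambda\to P^m$.
We let $s\in\fZ$ act on $P_\lambda^*$ by $s\xi=\xi\circ s$. Every antidominant weight of critical level can serve as $\lambda$, after a twist by a one-dimensional module.

\subsection{Reduction to degree zero}

Let $X=F(\fR_\Lambda)$. By \eqref{eq:Frobenius}, each $X_n$ is a copy of $P_\lambda^*$, and $s\in\fZ_j$ maps $X_n$ to $X_{n+j}$ by $\xi\mapsto s\xi$. We abbreviate $s_n=S_{1,n}$.

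\begin{lem}\label{lem:divisible}
For either sign and for every $n\ge2$, the operator $s_{\pm1}$ is surjective on $X$, and $s_{\pm n}$ maps the kernel of $s_{\pm1}$ onto itself.
\end{lem}

\begin{proof}
Call a pair $(a,b)$ of commuting operators \emph{coregular} if $a$ is surjective and $b$ maps $\ker a$ onto itself.
This property passes to direct sums, to directed unions and, by the snake lemma, to extensions.
Two distinct generators of a graded polynomial algebra form a coregular pair on the restricted dual of a free module.

The module $P^m$ has a finite Verma flag, so $(s_{-1},s_{-n})$ is coregular on $(P^m)^*$ by Theorem \ref{thm:FF}(b). Hence it is coregular on $P_\lambda^*$ and on $X$.

By Proposition \ref{prop:Frobenius}, each $I^m_\nu$ has a finite filtration by modules $M^c_\mu$. By Lemma \ref{lem:dualVerma}, the pair $(s_1,s_n)$ is coregular on $I^m_\nu$, hence on $\fR_\Lambda$.
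The functor $F$ is exact and commutes with the shifts, so this pair is coregular on $X$.
\end{proof}

\begin{prop}\label{prop:degreezero}
The action map $\fZ\ot_ZX_0\to X$ is an isomorphism.
\end{prop}

\begin{proof}
The map is bijective in degree $0$, and it is surjective because $s_{\pm1}$ are. Let $n>0$, $b\in\fZ_n$ and $\xi\in X_0$.
Writing $\xi=s_1^ns_{-1}^n\zeta$ with $\zeta\in X_0$, we get $b\ot\xi=s_1^n\ot bs_{-1}^n\zeta$.
Thus every element of $\fZ_n\ot_ZX_0$ has the form $s_1^n\ot\xi$. Assume that it lies in the kernel, that is, $s_1^n\xi=0$.

Let $n\ge2$. Lemma \ref{lem:divisible} and the exact sequences
$$0\to\ker s_1\to\ker s_1^p\xrightarrow{\ s_1\ }\ker s_1^{p-1}\to0$$
show that $s_n$ maps $\ker s_1^n$ onto itself. So $\xi=s_n\xi'$, where $\xi'\in X_{-n}$ and $s_1^n\xi'=0$. Write $\xi'=s_{-1}^n\zeta$ with $\zeta\in X_0$. Then
$$s_1^n\ot\xi=s_1^ns_ns_{-1}^n\ot\zeta=s_n\ot s_1^n\xi'=0 .$$
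This proves injectivity in degrees $n\ge2$. Reversing all signs, we get it in degrees $n\le-2$.

Let $n=1$. Write $\xi=s_2^2\xi'$, where $\xi'\in X_{-4}$ and $s_1\xi'=0$, and lift $\xi'$ to $\eta\in\fZ_{-4}\ot_ZX_0$.
Injectivity in degrees $-3$ and $0$ gives $s_1\eta=0$ and $s_2^2\eta=1\ot\xi$. Hence $s_1\ot\xi=s_2^2s_1\eta=0$. The case of degree $-1$ is symmetric.
\end{proof}

\subsection{The Peter-Weyl theorem}

We give $P_\lambda^*\ot P_\lambda$ the linear topology in which a subspace $U$ is open if for every $\xi\in P_\lambda^*$ there is an $m$ with $\xi\ot K^m\subset U$. Let
\begin{equation}
J=\bigl\<\,z\xi\ot v-\xi\ot zv\,\bigr\>,\qquad z\in Z,\ \xi\in P_\lambda^*,\ v\in P_\lambda .
\end{equation}
Its closure $\bar J$ is the intersection of the open subspaces containing $J$. We set
\begin{equation}
P_\lambda^*\hot_ZP_\lambda=(P_\lambda^*\ot P_\lambda)/\bar J .
\end{equation}

\begin{thm}\label{thm:main}
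Let $\Lambda$ be any block of critical level, and let $\lambda\in\Lambda$ be antidominant. Then $\fR_\Lambda$ is spanned by the matrix elements of $P_\lambda$,
and $\Phi$ induces an isomorphism of $\hg\oplus\hg$-modules
\begin{equation}
P_\lambda^*\hot_ZP_\lambda\cong\fR_\Lambda .
\end{equation}
\end{thm}

\begin{proof}
Put $\cP_n=P_\lambda\<n\>$ and $\cP=\bigoplus_n\cP_n$, and let $s\in\fZ_j$ map $\cP_{n+j}$ to $\cP_n$ by its action on $P_\lambda$.
Then $\cP\to\cP^m$ is a surjection of right $\fZ$-modules, whose kernel has components $\cK^m_n=K^{m-n}\<n\>$.
Put $X^m=F(\fR^m_\Lambda)$, so that $X=\bigcup_mX^m$ and $X^m_j=0$ for $j>m$. By Proposition \ref{prop:degreezero}, the natural map
\begin{equation}\label{eq:iota}
(P_\lambda^*\ot P_\lambda)/J=X_0\ot_Z\cP_0\longrightarrow X\ogr_{\fZ}\cP
\end{equation}
is bijective, with the inverse $s\xi\ot v\mapsto\xi\ot sv$. It is compatible with the matrix elements maps.
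By Theorem \ref{thm:truncated}, the image of $X^m\ogr_{\fZ}\cP$ under $\Phi$ is $\fR^m_\Lambda$. Therefore $\Phi:P_\lambda^*\ot P_\lambda\to\fR_\Lambda$ is surjective.

The kernel of this map contains $J$, and it is open because it contains every $(P^m)^*\ot K^m$. It remains to show that $\ker\Phi\subset U$ for every open subspace $U\supset J$.
Using \eqref{eq:iota}, we regard the projection to $(P_\lambda^*\ot P_\lambda)/U$ as a map $\pi$ on $X\ogr_{\fZ}\cP$. We claim that
\begin{equation}\label{eq:claim}
\pi(x\ot\cK^m_n)=0\qquad\text{for all }x\in X^m_n .
\end{equation}

We have $x=s\xi$ for some $s\in\fZ_n$ and $\xi\in X_0$. Since $U$ is open and $s$ preserves each $K^p$, there is an $l\ge m$ such that $\pi(x\ot\cK^l_n)=0$. Consider the module
$$V=\cP^l_n\Big/\sum_{j>m}\cP^l_j\,\fZ_{j-n}.$$
By projectivity and \eqref{eq:density}, we have $F_j(V)=0$ for all $j>m$. Moreover $V=V^\circ$ by Lemma \ref{lem:components}, so $V\in\cO^m$ by Lemma \ref{lem:trace}(a).
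The largest quotient of $\cP^l_n$ in $\cO^m$ is $\cP^m_n$, and therefore
$$\cK^m_n\subset\cK^l_n+\sum_{j>m}\cP_j\,\fZ_{j-n}.$$
For $j>m$, $v\in\cP_j$ and $b\in\fZ_{j-n}$ we have $x\ot vb=bx\ot v=0$, because $bx\in X^m_j=0$. This proves \eqref{eq:claim}.

Now let $w\in\ker\Phi$, and choose $m$ such that $w\in X^m_0\ot\cP_0$. By \eqref{eq:claim}, the element $\pi(w)$ depends only on the image of $w$ in $X^m\ogr_{\fZ}\cP^m$.
This image is zero by Theorem \ref{thm:truncated}. Hence $w\in U$.
\end{proof}

\subsection{Endomorphisms and the graded center}

Following \cite{AF}, let $\mathcal A_n$ be the space of natural transformations $a_V:V\<n\>\to V$ on $\cO_\Lambda$ which commute with the shift,
so that $a_{V\<1\>}=a_V$ as linear maps. The algebra $\mathcal A=\bigoplus_n\mathcal A_n$ is the \emph{graded center} of the block.

Let $\mathfrak S=\C[S_{1,0},\dots,S_{r,0}]$. The degreewise completion of $\fZ$ has the components
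\begin{equation}
\hat\fZ_n=\prod_{l\ge0}\fZ^-_{n-l}\ot\mathfrak S\ot\fZ^+_l .
\end{equation}
Every vector of a module in $\cO_\Lambda$ is killed by $\fZ^+_l$ for large $l$, so there is a map $\hat\fZ_n\to\mathcal A_n$.
By Theorems \ref{thm:FF}(a) and \ref{thm:Soergel}, we can choose a subspace $\mathcal C\subset\mathfrak S$ which maps isomorphically onto $\mathcal C_{\bar\lambda}$.
Its dimension is $|\Lambda_0|$.

Put $E^m_n=\Hom_{\hg}(P^m\<n\>,P^m)$. The inclusions $\fZ_n\cdot\id\subset E^m_n\subset F_n(P^m)$ are equalities by \eqref{eq:density}.
Thus $\fZ_n$ surjects onto $E^m_n$, and the spaces $E^m_n$ form an inverse system.

\begin{thm}\label{thm:center}
For every block of critical level and every $n\in\Z$, both maps
\begin{equation}\label{eq:center}
\prod_{l\ge0}\fZ^-_{n-l}\ot\mathcal C\ot\fZ^+_l\longrightarrow\mathcal A_n\longrightarrow\varprojlim_mE^m_n
\end{equation}
are bijective. In particular, $\mathcal A$ is a quotient of $\bigoplus_n\hat\fZ_n$.
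\end{thm}

\begin{proof}
We first show by induction on $m$ that the map
\begin{equation}\label{eq:basis}
\bigoplus_{l=0}^m\fZ^-_{n-l}\ot\mathcal C\ot\fZ^+_l\longrightarrow E^m_n
\end{equation}
is surjective. Both sides vanish for $m<0$. By Proposition \ref{prop:density}, the kernel of $E^m_n\to E^{m-1}_n$ lies in the image of $\fZ_{n-m}\fZ_m$.
This image is spanned by products $s^-s^0s^+$ with $s^0\in\mathfrak S$, homogeneous $s^\pm\in\fZ^\pm$, and $\deg s^+\ge m$.
If $\deg s^+>m$, then $s^+$ kills $P^m$, whose generator has degree $0$. If $\deg s^+=m$, then $s^+\cdot\id$ belongs to $F_m(P^m)=\V((P^m)_m)$.
The algebra $\mathfrak S$ acts on this space through $\mathcal C_{\bar\lambda}$, so we may take $s^0\in\mathcal C$. This completes the induction.

By Theorem \ref{thm:FF}(b,c), we have $[M_\mu:L_{\lambda+j\delta}]=\dim\fZ^-_{j-\deg\mu}$. The BGG reciprocity now gives
$$\dim E^m_n=[P^m:L_{\lambda+n\delta}]=\sum_{l=0}^m|\Lambda_0|\,\dim\fZ^-_{-l}\,\dim\fZ^-_{n-l}.$$
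Hence \eqref{eq:basis} is bijective. Passing to the limit, we see that the composition in \eqref{eq:center} is bijective.

It remains to check that the second map is injective. Suppose that $a\in\mathcal A_n$ vanishes on all $P^m$. Then it vanishes on their shifts $\cP^m_j$,
and so on each $\fR^m_\Lambda$, which is a quotient of a direct sum of such modules by Theorem \ref{thm:truncated}.
By \eqref{eq:Frobenius}, homomorphisms to $\fR^m_\Lambda$ separate the vectors of any finitely generated $V\in\cO^m$. Therefore $a=0$.
\end{proof}

We can now see how \eqref{eq:Styrkas} is contained in Theorem \ref{thm:truncated}. Take $m=0$ there, and consider the subspaces on which both copies of $\mathbf d$ act by zero.
In $\fR^0_\Lambda$ this subspace is the span of the matrix elements of the block of $\bar\lambda$ in $\bO$.
The degree zero component of $\cP^0$ is $\bigoplus_{l\ge0}(P^l)_l$. The action of $\fZ^+_l$ gives a map $\bar P_{\bar\lambda}\ot\fZ^+_l\to(P^l)_l$ between sums of big projectives.
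It becomes \eqref{eq:basis} with $m=n=l$ after applying $\V$, and so it is an isomorphism. Thus the degree zero component of $\cP^0$ is $\bar P_{\bar\lambda}\ot\fZ^+$, and the generators of $\fZ^-$ act on it by zero.
The tensor product over $\fZ$ therefore reduces to $\bar P^*_{\bar\lambda}\ot_{Z(\g)}\bar P_{\bar\lambda}$.

\section{Generalization to an arbitrary level.}

\subsection{One projective module is not enough}

Theorem \ref{thm:main} does not hold at all levels. Let $\g=\mathfrak{sl}(2,\C)$, and let $\Lambda$ contain a dominant integral weight $\lambda_0$ of $\hg$.
For $x,y$ in the affine Weyl group, $[M_{x\cdot\lambda_0}:L_{y\cdot\lambda_0}]$ is $1$ if $x\le y$ and $0$ otherwise \cite{RW2}.
The degrees in $\Lambda$ are bounded above, so the modules $P^m_\mu$ stabilize to projectives $P_\mu$ with finite Verma flags.
If $P$ has a Verma flag of length $p$, then each $L_\mu^*\ot L_\mu$ occurs in $P^*\ot P$ at most $p^2$ times.
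By \eqref{eq:Frobenius}, its multiplicity in $\fR_\Lambda$ for $\mu=y\cdot\lambda_0$ is $[P_\mu:L_\mu]=|\{x\mid x\le y\}|$, which is unbounded.
So the matrix elements of finitely many indecomposable projectives never span $\fR_\Lambda$.

\subsection{The Drinfeld-Sokolov reduction}

Let $k\in\C$ be arbitrary. Let $\mathcal W^k$ be the principal $\mathcal W$-algebra of $\g$ at level $k$,
and let $\U(\mathcal W^k)$ be the graded associative algebra generated by the Fourier modes of its fields.
Let $\chi$ be the character of $\n_-[t,t^{-1}]$ given on the Chevalley generators by $\chi(\mathbf f_it^n)=\delta_{n,0}$. The ``minus'' reduction
\begin{equation}
H(V)=H^{\frac\infty2+0}\bigl(\n_-[t,t^{-1}],\,V\ot\C_\chi\bigr)
\end{equation}
of a module $V\in\cO_\Lambda$ is a $\mathcal W^k$-module, graded by $\mathbf d$.

\begin{thm}[{\cite[\S7]{A1}, see also \cite{A2}}]\label{thm:Arakawa}
For every $k\in\C$ the functor $H$ is exact, and has the following properties.
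\begin{enumerate}
\item[(a)] For $V\in\cO^n$, the component $H(V)_n$ is naturally isomorphic to $H_0(\n_-,V_n\ot\C_\chi)$, and there are no components of higher degree.
The zero modes act on $H(V)_n$ through the isomorphism of the Zhu algebra of $\mathcal W^k$ with $Z(\g)$.
\item[(b)] For $\mu\in\Lambda_n$, the module $H(M_\mu)$ is a Verma module over $\mathcal W^k$, generated in degree $n$.
Every nonzero graded submodule of $H(M^c_\mu)$ contains $H(M^c_\mu)_n$.
\item[(c)] The module $H(L_\mu)$ is simple if $\mu$ is antidominant, and zero otherwise.
\end{enumerate}
\end{thm}

The finiteness assumptions made in \cite{A1} hold for subquotients of finitely generated modules. Exactness and (a) extend to all of $\cO_\Lambda$, because $H$ commutes with directed unions.

\begin{thm}\label{thm:W}
Let $\Lambda$ be any block of any level $k\in\C$. For $m\in\Z$ put
\begin{equation}
\cP^m=\bigoplus_n\cP^m_n,\qquad\cP^m_n=\bigoplus_{\mu\in\Lambda\text{ antidominant}}(P^m_\mu)^{\oplus\dim H(L_\mu)_n}.
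\end{equation}
Then $\cP^m$ carries a right action of $\U(\mathcal W^k)$, which produces all $\hg$-homomorphisms between the modules $\cP^m_n$.
There are isomorphisms of $\hg$-modules and of $\hg\oplus\hg$-modules respectively,
\begin{equation}\label{eq:W}
(1\ot H)(\fR^m_\Lambda)\cong(\cP^m)^*,\qquad\fR^m_\Lambda\cong(\cP^m)^*\ogr_{\U(\mathcal W^k)}\cP^m .
\end{equation}
As a functor to graded $\mathcal W^k$-modules, $H$ is fully faithful on the finitely generated projective objects of $\cO^m$.
\end{thm}

\begin{proof}
We check that $H$ is a Whittaker functor over $\U(\mathcal W^k)$. It is exact and commutes with direct sums. Theorem \ref{thm:Arakawa}(b) gives (W3).
It also gives (W1), since Verma modules over $\mathcal W^k$ have finite-dimensional graded components.
The functor $E\mapsto H_0(\n_-,E\ot\C_\chi)$ on $\bO$ is exact, one-dimensional on the simple modules with antidominant highest weight, and zero on the other simple modules \cite{Ko,Ba}.
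Hence it is isomorphic to $\V$, by the argument of Lemma \ref{lem:representable}. An isomorphism of functors commutes with $Z(\g)$, so (W2) follows from Theorem \ref{thm:Arakawa}(a).

By Lemma \ref{lem:representable} and Theorem \ref{thm:Arakawa}(c), the module $\cP^m_n$ represents $V\mapsto H(V)_n$ on $\cO^m$.
The assertions now follow from Proposition \ref{prop:density}, Theorem \ref{thm:truncated} and Corollary \ref{cor:structure}.
\end{proof}

The first isomorphism in \eqref{eq:W} is the affine counterpart of the Borel-Weil realization \cite[Theorem 3.4]{St}, with $H$ in place of the Whittaker vectors.
At noncritical levels, the statement about homomorphisms between the $\cP^m_n$ is closely related to the work of Dhillon and Raskin \cite{DR},
who realize the category $\cO$ of $\mathcal W^k$ by Iwahori-Whittaker $\hg'$-modules.

\begin{thebibliography}{FKMO}
\frenchspacing

\bibitem[A1]{A1}
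T. Arakawa,
Representation theory of $\mathcal W$-algebras.
Invent. Math. 169 (2007), 219--320.

\bibitem[A2]{A2}
T. Arakawa,
Representation theory of $W$-algebras, II.
Adv. Stud. Pure Math. 61 (2011), 51--90.

\bibitem[A3]{A3}
T. Arakawa,
Characters of representations of affine Kac-Moody Lie algebras at the critical level.
arXiv:0706.1817.

\bibitem[AF]{AF}
T. Arakawa, P. Fiebig,
On the restricted Verma modules at the critical level.
Trans. Amer. Math. Soc. 364 (2012), 4683--4712. arXiv:0812.3334.

\bibitem[Ba]{Ba}
E. Backelin,
Representation of the category $\mathcal O$ in Whittaker categories.
Internat. Math. Res. Notices 1997, no. 4, 153--172.

\bibitem[DGK]{DGK}
V. Deodhar, O. Gabber, V. Kac,
Structure of some categories of representations of infinite-dimensional Lie algebras.
Adv. in Math. 45 (1982), 92--116.

\bibitem[DR]{DR}
G. Dhillon, S. Raskin,
Localization for affine $\mathcal W$-algebras.
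arXiv:2010.11434.

\bibitem[FK]{FK}
M. Fang, S. Koenig,
Endomorphism algebras of generators over symmetric algebras.
J. Algebra 332 (2011), 428--433.

\bibitem[FF]{FF}
B. Feigin, E. Frenkel,
Affine Kac-Moody algebras at the critical level and Gelfand-Dikii algebras.
Internat. J. Modern Phys. A 7, Suppl. 1A (1992), 197--215.

\bibitem[FKM]{FKM}
E. Feigin, A. Khoroshkin, I. Makedonskyi,
Peter-Weyl, Howe and Schur-Weyl theorems for current groups.
arXiv:1906.03290.

\bibitem[FKMO]{FKMO}
E. Feigin, A. Khoroshkin, I. Makedonskyi, D. Orr,
Peter-Weyl theorem for Iwahori groups and highest weight categories.
arXiv:2307.02124.

\bibitem[Fi1]{Fi1}
P. Fiebig,
Centers and translation functors for the category $\mathcal O$ over Kac-Moody algebras.
Math. Z. 243 (2003), 689--717.

\bibitem[Fi2]{Fi2}
P. Fiebig,
The combinatorics of category $\mathcal O$ over symmetrizable Kac-Moody algebras.
Transform. Groups 11 (2006), 29--49.

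\bibitem[Fi3]{Fi3}
P. Fiebig,
Subquotient categories of the affine category $\mathcal O$ at the critical level.
arXiv:1510.09131.

\bibitem[Fr]{Fr}
E. Frenkel,
Langlands correspondence for loop groups.
Cambridge Studies in Advanced Mathematics, 103. Cambridge University Press, 2007.

\bibitem[FG]{FG}
E. Frenkel, D. Gaitsgory,
Local geometric Langlands correspondence and affine Kac-Moody algebras.
Algebraic geometry and number theory, 69--260, Progr. Math., 253, Birkh\"auser, 2006.

\bibitem[H]{H}
J. Humphreys,
Representations of semisimple Lie algebras in the BGG category $\mathcal O$.
Graduate Studies in Mathematics, 94. Amer. Math. Soc., 2008.

\bibitem[KK]{KK}
V. Kac, D. Kazhdan,
Structure of representations with highest weight of infinite-dimensional Lie algebras.
Adv. in Math. 34 (1979), 97--108.

\bibitem[KP]{KP}
V. Kac, D. Peterson,
Regular functions on certain infinite-dimensional groups.
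Arithmetic and geometry, Vol. II, 141--166, Progr. Math., 36, Birkh\"auser, 1983.

\bibitem[KSX]{KSX}
S. K\"onig, I. H. Slung{\aa}rd, C. Xi,
Double centralizer properties, dominant dimension, and tilting modules.
J. Algebra 240 (2001), 393--412.

\bibitem[Ko]{Ko}
B. Kostant,
On Whittaker vectors and representation theory.
Invent. Math. 48 (1978), 101--184.

\bibitem[Ku]{Ku}
J. K\"ubel,
Centers for the restricted category $\mathcal O$ at the critical level over affine Kac-Moody algebras.
arXiv:1301.6016.

\bibitem[RW1]{RW1}
A. Rocha-Caridi, N. Wallach,
Projective modules over graded Lie algebras. I.
Math. Z. 180 (1982), 151--177.

\bibitem[RW2]{RW2}
A. Rocha-Caridi, N. Wallach,
Highest weight modules over graded Lie algebras: resolutions, filtrations and character formulas.
Trans. Amer. Math. Soc. 277 (1983), 133--162.

\bibitem[So]{So}
W. Soergel,
Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe.
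J. Amer. Math. Soc. 3 (1990), 421--445.

\bibitem[St]{St}
K. Styrkas,
Regular representation on the big cell and big projective modules in the category $\mathcal O$.
arXiv:math/0410588.

\end{thebibliography}
\end{document}
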